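\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Cu}{Cu}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[AF-embeddability via symbolic extensions]{AF-embeddability of crossed products by commuting automorphisms and endomorphisms via symbolic extensions}
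\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Crossed product, endomorphism, AF-embedding, quasidiagonality, stable finiteness, higher-rank graph}
\subjclass[2020]{46L05, 46L55}

\begin{abstract}
We consider an arbitrary action of $\Z^d$ on a compact metrizable space $X$. We prove that $C(X)\rtimes\Z^d$ embeds into an AF algebra if and only if it is stably finite, and that this happens exactly when no subshift obtained by coding the orbits with a finite closed cover carries a non-zero non-negative coboundary. This extends Pimsner's theorem from $d=1$ to all $d$ and answers a question of Voiculescu. No minimality, freeness or invariant measure of full support is assumed, and $\Z^d$ may be replaced by any countable locally virtually polycyclic group.

For zero-dimensional spaces, and for combinatorial actions on AF algebras, we obtain the same conclusion for all amenable groups of finite asymptotic dimension. As a consequence, stable finiteness implies AF-embeddability for crossed products of commutative $C^*$-algebras by commuting injective endomorphisms, and for the $C^*$-algebras of all row-finite higher-rank graphs without sources.
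\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Crossed products by endomorphisms first appeared, in the work of Cuntz \cite{cuntz} and Paschke \cite{Paschke}, as a source of infinite simple $C^*$-algebras. Much is now known about the non-simple ones too. In particular, Kwa\'sniewski \cite{kwa} showed that an endomorphism can be replaced by a reversible extension without changing the crossed product, and used this to describe the gauge-invariant ideals. Knowing the ideals does not settle another basic question. Which of these algebras are finite, and is their finiteness always explained by finite-dimensional approximations?

For a single transformation the answer is classical. Pimsner \cite{Pimsner} proved that $C(X)\rtimes\Z$ is AF-embeddable if and only if it is quasidiagonal, if and only if it is stably finite, if and only if every point of $X$ is chain recurrent. Following Voiculescu \cite{Voi86}, Brown \cite{Brown} proved an analogous theorem for automorphisms of AF algebras. Voiculescu \cite{Voi93} asked what happens for two commuting homeomorphisms:
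$$
\textit{when does } C(X)\rtimes\Z^2 \textit{ embed into an AF algebra?}
$$
This is also a test case for the problem of Blackadar and Kirchberg \cite{BK}, whether stably finite nuclear $C^*$-algebras are quasidiagonal.

The question is understood when there is a faithful trace. Lin \cite{Lin} showed that $C(X)\rtimes\Z^d$ embeds into a unital \emph{simple} AF algebra exactly when $X$ has an invariant probability measure of full support. Building on \cite{TWW}, Schafhauser \cite{Sch20} extended this to all amenable groups. For higher-rank graphs, finiteness has been characterized in the cofinal case \cite{CHS}, \cite{Sch20}, and in rank one \cite{Sch15}. For free groups, matrix approximations were studied in \cite{KN}, \cite{Rainone}. The case left open is the one governed by ideals. A wandering open set gives an ideal on which all bounded traces vanish, and a finite crossed product may have infinite quotients. To our knowledge no analogue of Pimsner's theorem has been available here for $d\geq 2$; see the recent discussion in \cite{Bell}.

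\medskip

In the present paper we answer Voiculescu's question. A finite closed cover $\V$ of a $G$-space $X$ defines the subshift $\Sigma(\V)$ of all $\V$-names of orbits. We call a zero-dimensional system \emph{incompressible} if no non-zero continuous function with values in $\{0,1,2,\dots\}$ is a coboundary. Our main result (Theorem \ref{main}) says that for $G=\Z^d$, and for every countable group whose finitely generated subgroups are virtually polycyclic, the following are equivalent:
\begin{itemize}
\item[1)] $C(X)\rtimes G$ is AF-embeddable,
\item[2)] $C(X)\rtimes G$ is quasidiagonal,
\item[3)] $C(X)\rtimes G$ is stably finite,
\item[4)] all the subshifts $\Sigma(\V)$ are incompressible.
\end{itemize}
Condition 4) amounts to solvability of explicit finite systems of linear inequalities. For $d=1$ it is chain recurrence (Remark \ref{frequencies}). For zero-dimensional $X$, and for combinatorial actions on AF algebras, we prove the corresponding result for all amenable groups whose finitely generated subgroups have finite asymptotic dimension (Theorem \ref{embedding}). This removes the cofinality assumption from the results on higher-rank graphs (Corollary \ref{graphs}). We do not treat arbitrary amenable groups or arbitrary actions on AF algebras.

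As in \cite{kwa}, our strategy is to pass to an extension of the system for which the problem is easier, and then to translate back. Here the extension is symbolic. An incompressible zero-dimensional system has a faithful invariant measure with values in a totally ordered group, in which infinitesimal weights are allowed; such orders were used in \cite{Spielberg}, \cite{Brown}. This measure gives an embedding $\iota$ into an AF algebra $E$ in which the action is locally implemented by permutation matrices. For $d\geq 2$ these matrices do not satisfy the relations of the group, and correcting them meets homotopy obstructions in every even degree. We remove all the obstructions at once by averaging over the finitely many choices of permutations. The result is an embedding
$$
C(X)\rtimes G\hookrightarrow E\otimes\K\otimes (C(Y)\rtimes G)
$$
with $Y$ minimal. The infinitesimals are now confined to $E$, and Schafhauser's theorem applies to the last factor. The use of obstruction theory with uniform estimates is in the spirit of Izumi and Matui \cite{IM}. Almost equivariant maps into finite-dimensional complexes are used as in \cite{GWY}, \cite{SWZ}.

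In the converse direction the difficulty is that $C(X)$ may have no non-trivial projections. We show that a non-negative coboundary on $\Sigma(\V)$ singles out an invariant open subset of $X$. The coboundary descends to a $K_0$-class of the corresponding ideal, and this class is an index on which all traces are strictly positive.

The paper is organized as follows. Section \ref{sec:systems} introduces incompressible systems and symbolic extensions. Section \ref{sec:families} contains the main construction, and Section \ref{sec:embeddings} derives the embeddings from it. Section \ref{sec:infinite} proves the converse and the main theorem. Applications to endomorphisms are given in Section \ref{sec:applications}.

\subsection{Preliminaries and notation}
Throughout, $G$ is a countable amenable group, so that full and reduced crossed products agree. We write $\K$ for the compact operators on $\ell^2(\N)$. A $C^*$-algebra is \emph{stably finite} if every isometry in a matrix algebra over its unitization is unitary. AF-embeddability implies quasidiagonality, which implies stable finiteness. Each of these properties passes to subalgebras and is invariant under stable isomorphism. We use the following special case of the main result of \cite{Sch20}.

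\begin{thm}[Schafhauser]\label{schafhauser}
If $G$ acts minimally on a compact metrizable space $Y$, then $C(Y)\rtimes G$ is AF-embeddable.
\end{thm}

For homomorphisms $\rho,\rho'$ from a finite-dimensional $C^*$-algebra $F$ to a $C^*$-algebra $B$, we denote by $\|\rho-\rho'\|$ the norm of the linear map $\rho-\rho'$. We put
\begin{equation}\label{intertwiner}
z(\rho,\rho'):=\int_{U(F)}\rho(u)\rho'(u)^*\,du .
\end{equation}
The contraction $z=z(\rho,\rho')$ lies in $\rho(1)B\rho'(1)$ and satisfies $\rho(a)z=z\rho'(a)$ for $a\in F$. It is within $\|\rho-\rho'\|$ of both $\rho(1)$ and $\rho'(1)$. If this distance is less than $1$, the polar part $w$ of $z$ belongs to $B$, and $w^*w=\rho'(1)$, $w\rho'(\cdot)w^*=\rho$.

\section{Incompressible systems and symbolic extensions}\label{sec:systems}

\subsection{Combinatorial actions}
A homomorphism between finite-dimensional algebras with fixed systems of matrix units will be called \emph{standard} if it sends each matrix unit to a sum of distinct matrix units. Two unital standard homomorphisms that agree on $K_0$ are conjugate by a permutation matrix.

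\begin{defn}
An action $\al$ of $G$ on an AF algebra $D$ is \emph{combinatorial} if $D$ is the closure of a sequence $D_1\subseteq D_2\subseteq\dots$ of finite-dimensional subalgebras with standard inclusions, and each $\al_g$ maps each $D_j$ into some $D_{j'}$ by a standard homomorphism.
\end{defn}

Every action on a zero-dimensional compact metrizable space $Z$ induces a combinatorial action on $C(Z)$.

\begin{defn}
A \emph{coboundary} is a finite sum of elements $x-\al_{g*}(x)$, where $x\in K_0(D)$ and $g\in G$. We say that $\al$ is \emph{incompressible} if $0$ is the only coboundary in $K_0(D)^+$. We use the same term for a zero-dimensional $G$-space $Z$. In this case the coboundaries are the functions $\sum_i (b_i-b_i\circ g_i)$ with $b_i\in C(Z,\Z)$, $g_i\in G$.
\end{defn}

\begin{prop}\label{target}
Let $\al$ be an incompressible combinatorial action on a unital algebra $D$, with $1\in D_1$. There are a unital AF algebra $E$ such that $K_0(E)$ is a $\Q$-vector space, a unital embedding $\iota:D\to E$, and finite groups $\Gamma_1\subseteq\Gamma_2\subseteq\dots\subseteq U(E)$ with the following property. For all $g\in G$ and $j\in\N$ there is $u\in\bigcup_m\Gamma_m$ such that
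$$
u\,\iota(a)\,u^*=\iota(\al_g(a)),\qquad a\in D_j .
$$
\end{prop}
\begin{proof}
Let $H$ be the quotient of $K_0(D)$ by the coboundaries, tensored with $\Q$, and let $\kappa:K_0(D)\to H$ be the natural map. By incompressibility, $\kappa$ does not vanish on any non-zero positive element. Hence $\kappa(K_0(D)^+)$ generates a proper cone. By Zorn's lemma this cone is contained in the positive cone of a total order on the $\Q$-vector space $H$. Then $H$ is a countable dimension group with order unit $\kappa[1]$. By \cite{EHS}, it is the ordered $K_0$-group of a unital AF algebra $E$. We write $E$ as a limit of finite-dimensional algebras $E_m$ with unital standard inclusions, and let $\Gamma_m$ be the group of permutation matrices in $E_m$.

The restriction of $\kappa$ to $K_0(D_j)$ is induced by a unital standard homomorphism into some $E_m$. Conjugating by permutation matrices, we arrange that these homomorphisms extend one another. They define $\iota$, which is injective because $\kappa$ kills no non-zero positive element. Finally, $\iota|_{D_j}$ and $\iota\circ\al_g|_{D_j}$ are standard, and they agree on $K_0$ when viewed as maps into a sufficiently large $E_m$. So they are conjugate by an element of $\Gamma_m$.
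\end{proof}

\subsection{Names of orbits}
Let $X$ be a compact metrizable $G$-space and $\V=(V_i)_{i\in\mathsf A}$ a finite closed cover of $X$. Put $\mathsf A(x):=\{i: x\in V_i\}$.

\begin{defn}
A \emph{$\V$-name} of $x\in X$ is an element $z$ of $\prod_{g\in G}\mathsf A(g^{-1}x)\subseteq \mathsf A^G$. We put
$$
Z(\V):=\{(x,z): z\textrm{ is a $\V$-name of }x\}\subseteq X\times\mathsf A^G,
$$
and denote by $\Sigma(\V)$ the projection of $Z(\V)$ to $\mathsf A^G$.
\end{defn}

Both sets are compact, and invariant when $G$ acts on $\mathsf A^G$ by $(hz)(g)=z(h^{-1}g)$. It is essential that we admit \emph{all} names of a point.

\begin{lem}\label{inverse limit}
If $\Sigma(\V)$ is incompressible for every $\V$, then $X$ is a factor of an incompressible zero-dimensional compact metrizable $G$-space.
\end{lem}
\begin{proof}
Take finite closed covers $\V_n$ whose meshes tend to zero. Let $\mathcal W_n$ be the join of $\V_1,\dots,\V_n$, indexed by the product of the index sets. The natural maps $\Sigma(\mathcal W_{n+1})\to\Sigma(\mathcal W_n)$ are surjective. Every point of the inverse limit is a sequence of names of a unique point of $X$, and this defines a factor map onto $X$. Finitely many integer-valued continuous functions on the inverse limit always factor through a single $\Sigma(\mathcal W_n)$. So the limit is incompressible.
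\end{proof}

\begin{rem}\label{frequencies}
By Stiemke's theorem of the alternative, a subshift is incompressible if and only if, for every finite $W\subseteq G$, one can give strictly positive weights to its $W$-patterns so that the marginals on any two subsets of $W$ that are translates of each other agree. For $G=\Z$ this means that every edge of every graph of words lies on a cycle. Applied to all $\Sigma(\V)$, this is chain recurrence of $X$.
\end{rem}

\begin{ex}
Let $\Sigma\subseteq\{0,1\}^{\Z^2}$ be the closure of the set of indicator functions of finite rectangles. Counting patterns on large tori, each containing one rectangle, gives weights as above. So $\Sigma$ is incompressible. However, its invariant probability measures live on the two constant configurations. Moreover, $\Sigma$ contains the orbit closure of a quadrant, on which a mixed second difference of $z\mapsto z(0)$ is a non-zero non-negative coboundary. Thus $C(\Sigma)\rtimes\Z^2$ has no faithful trace and has a quotient that is not stably finite. By Theorem \ref{embedding} it is nevertheless AF-embeddable.
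\end{ex}

\section{Coherent families of embeddings}\label{sec:families}

In this section we fix $D$, $\al$, $E$, $\iota$ and $\Gamma_m$ as in Proposition \ref{target}.

\subsection{Spaces of embeddings}
Let $\St$ be the set of columns $v\in\ell^2(\N,E)$ with $v^*v=1$. For a unital homomorphism $\rho$ from a finite-dimensional algebra $F$ to $E$ we put
$$
\HH(\rho):=\{v\rho(\cdot)v^*: v\in\St\},\qquad C(\rho):=\rho(F)'\cap E .
$$
Thus $\HH(\rho)$ is a metric space of homomorphisms $F\to E\otimes\K$. The algebra $C(\rho)$ is isomorphic to a finite direct sum of corners of $E$. It is therefore AF, and $K_0(C(\rho))$ is a $\Q$-vector space.

To obtain estimates independent of $\rho$, we consider products with the supremum metric. A continuous map from a compact metric space into such a product is the same thing as a uniformly equicontinuous family of maps into the factors.

\begin{lem}\label{homotopy lemma}
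Let $(\rho_i)_{i\in I}$ be a family of homomorphisms as above, and put $\HH:=\prod_i\HH(\rho_i)$.
\begin{itemize}
\item[i)] The product $\prod_i\St$ is weakly contractible.
\item[ii)] $\HH$ is path connected, and $\pi_k(\HH)=0$ for odd $k$.
\item[iii)] For even $k\geq2$ we have $\pi_k(\HH(\rho_i))\cong K_0(C(\rho_i))$. The coordinate projections identify $\pi_k(\HH)$ with the group of \emph{bounded} families $(x_i)$, that is, those for which there is $n$ with $-n[1]\leq x_i\leq n[1]$ for all $i$.
\end{itemize}
\end{lem}
\begin{proof}
i). Let $v_i:S^k\to\St$ be an equicontinuous family. Each $v_i$ has compact range, so there is a basis vector $e_{n_i}$ with $\|e_{n_i}^*v_i(x)\|\leq1/4$ for all $x$. For $t\in[0,1]$ the column $w=(1-t)v_i(x)+te_{n_i}$ satisfies $w^*w\geq3/8$. Hence $w(w^*w)^{-1/2}$ is an equicontinuous family of null-homotopies.

ii), iii). Let $C:=\prod_iC(\rho_i)$ be the $C^*$-algebraic product. The fibres of the surjection $\prod_i\St\to\HH$ are the orbits of the free action of $U(C)$ by right multiplication. The polar parts of the intertwiners \eqref{intertwiner} give continuous sections over balls of radius $1/2$. So this is a principal bundle. By i), $\HH$ is path connected and $\pi_k(\HH)\cong\pi_{k-1}(U(C))$ for $k\geq1$.

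For every $n$ we have $C(\rho_i)\cong M_n(C_i')$ with $C_i'$ unital and AF, because $K_0(C(\rho_i))$ is divisible. Hence $C\cong M_n(C')$, where $C'=\prod_iC_i'$. In a unital AF algebra, every element is within $2\varepsilon$ of an element whose inverse has norm at most $1/\varepsilon$. Therefore $C'$ has stable rank one. For such an algebra the natural map $\pi_{k-1}(U_n(C'))\to K_k(C')$ is an isomorphism when $n\geq k+2$, see \cite{CL}, \cite{Rieffel}. Thus the natural map $\pi_{k-1}(U(C))\to K_k(C)$ is an isomorphism. The same holds for each factor, compatibly with the projections.

Unitaries in AF algebras are joined to $1$ by paths of length at most $4$, so $K_1(C)=0$. AF algebras have cancellation of projections, so $K_0(C)$ is the group of bounded families.
\end{proof}

\subsection{The main construction}
Let $P$ be the set of non-empty finite subsets of $G\times\N$ whose elements have distinct second coordinates. The group $G$ acts freely on $P$ by left multiplication in the first coordinate. For $\sigma\in P$ put
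$$
D_\sigma:=\bigcap_{(g,j)\in\sigma}\al_g(D_j).
$$
Then $D_{g\sigma}=\al_g(D_\sigma)$, and $\sigma\subseteq\tau$ implies $D_\tau\subseteq D_\sigma$. Let $N$ be the set of probability measures on $G\times\N$ whose support belongs to $P$. This is Milnor's join model for $EG$. We equip it with the $\ell^1$-metric and write $D_p:=D_{\supp p}$ for $p\in N$.

\begin{thm}\label{family}
There are injective homomorphisms $\Phi_p:D_p\to E\otimes\K$, $p\in N$, such that
\begin{itemize}
\item[i)] $\Phi_{gp}\circ\al_g=\Phi_p$ for all $g\in G$ and $p\in N$;
\item[ii)] for every $k\in\N$ and $\varepsilon>0$ there is $\delta>0$ with the following property: if $p,p'\in N$ have supports of size at most $k$ and $\|p-p'\|_1<\delta$, then
$$
\|\Phi_p(a)-\Phi_{p'}(a)\|\leq\varepsilon\|a\|,\qquad a\in D_p\cap D_{p'} .
$$
\end{itemize}
\end{thm}
\begin{proof}
\emph{Step 1. A category of permutations.} For $\sigma\in P$, let $g_\sigma$ be the first coordinate of the element of $\sigma$ with the least second coordinate. Put
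$$
\rho_\sigma:=\iota\circ\al_{g_\sigma}^{-1}|_{D_\sigma},\qquad \HH_\sigma:=\HH(\rho_\sigma).
$$
Then $\rho_{g\sigma}\circ\al_g=\rho_\sigma$. By Proposition \ref{target} and induction on $|\tau|$, there is a $G$-invariant order preserving function $m:P\to\N$ such that the finite sets
$$
\Mor(\sigma,\tau):=\{u\in\Gamma_{m(\tau)}: u\rho_\sigma(a)u^*=\rho_\tau(a)\textrm{ for } a\in D_\tau\},\qquad\sigma\subseteq\tau,
$$
are all non-empty. In particular, restriction maps $\HH_\sigma$ into $\HH_\tau$. We have $\Mor(g\sigma,g\tau)=\Mor(\sigma,\tau)$. If $\sigma\subseteq\tau\subseteq\upsilon$ and $u\in\Mor(\sigma,\tau)$, then
\begin{equation}\label{torsor}
\Mor(\tau,\upsilon)\ni u'\longmapsto u'u\in\Mor(\sigma,\upsilon)\quad\textrm{is a bijection.}
\end{equation}

We define a semi-simplicial set $M$. A $k$-simplex $s$ consists of a chain $\sigma_0\subseteq\dots\subseteq\sigma_k$ in $P$, an integer $l$ with $-1\leq l\leq k$, and elements $u_i\in\Mor(\sigma_{i-1},\sigma_i)$ for $1\leq i\leq l$. We call the vertices $0,\dots,l$ \emph{marked}. The face $d_js$ is obtained by deleting the $j$-th vertex. If $0<j<l$, we replace $u_j,u_{j+1}$ by $u_{j+1}u_j$. If the deleted vertex is the first or the last marked one, we discard the morphism attached to it. Let $M'\subseteq M$ consist of the simplices all of whose vertices are marked. The strictly increasing chains with no marked vertex form the barycentric subdivision of $N$.

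We write $D_s$, $\rho_s$, $\HH_s$ for the objects attached to the last term $\sigma_k$ of $s$. By a \emph{family} on a $G$-invariant semi-simplicial subset of $M$ we mean continuous maps $\Phi_s:\Delta^k\to\HH_s$, one for each $k$-simplex $s$ of this subset, such that
\begin{itemize}
\item[a)] on the $j$-th face of $\Delta^k$, the map $\Phi_s$ equals $\Phi_{d_js}$ followed by restriction to $D_s$;
\item[b)] $\Phi_{gs}(t)\circ\al_g=\Phi_s(t)$ for all $g\in G$ and $t\in\Delta^k$;
\item[c)] for each $k$, the maps $\Phi_s$ with $\dim s=k$ are equicontinuous.
\end{itemize}
Since $G$ acts freely on the simplices, we may make all choices below on orbit representatives and extend them by b).

\emph{Step 2. There is a family on $M'$.} By induction on $k$ we choose equicontinuous maps $v_s:\Delta^k\to\St$, for $s\in M'$ of dimension $k$, with $v_{gs}=v_s$. We require that $v_s$ equals $v_{d_js}$ on the $j$-th face for $j<k$, and equals $v_{d_ks}u_k^*$ on the last face. These prescriptions agree on intersections of faces, by the rule for composing morphisms. They extend over $\Delta^k$ by Lemma \ref{homotopy lemma} i). Then $\Phi_s:=v_s\rho_s(\cdot)v_s^*$ is a family on $M'$.

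\emph{Step 3. An averaged chain homotopy.} Let $s$ be a $k$-simplex as in Step 1. For $l\leq i\leq k$, let $r_i(s)$ be the rational chain which is the average of all simplices obtained from $s$ by marking also the vertices $l+1,\dots,i$ and choosing the missing morphisms in all possible ways. For $l<i\leq k$, let $s^{(i)}$ be the analogous average of $(k+1)$-simplices with underlying chain
$$
\sigma_0\subseteq\dots\subseteq\sigma_i\subseteq\sigma_i\subseteq\dots\subseteq\sigma_k,
$$
marked up to and including the first copy of $\sigma_i$. By \eqref{torsor}, a uniformly distributed morphism remains uniformly distributed after composition with any preceding morphism. This gives
$$
d_js^{(i)}=
\begin{cases}
(d_js)^{(i-1)}, & j<i,\\
r_{i-1}(s), & j=i,\\
r_i(s), & j=i+1,\\
(d_{j-1}s)^{(i)}, & j>i+1.
\end{cases}
$$
Put $h(s):=\sum_{i=l+1}^k(-1)^is^{(i)}$ and $r(s):=r_k(s)$. As $r_l(s)=s$, the usual prism computation yields
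\begin{equation}\label{prism}
\partial h+h\partial=\mathrm{id}-r .
\end{equation}
The map $h$ is equivariant and vanishes on $M'$, and $r$ takes values in chains on $M'$. All simplices occurring in $h(s)$ have the same last term as $s$, and the absolute values of their coefficients sum to at most $k+1$.

\emph{Step 4. The family extends to $M$.} By Lemma \ref{homotopy lemma} ii) it extends over the $1$-skeleton. Suppose that it is defined on $M'$ and on the $k$-skeleton, where $k\geq1$. For a $(k+1)$-simplex $s$ we then have a map $\partial\Delta^{k+1}\to\HH_s$. Let $o(s)\in\pi_k(\HH_s)$ be its class; base points are irrelevant since $\HH_s$ is simply connected. These maps are equicontinuous. If $k$ is odd, they extend equicontinuously by Lemma \ref{homotopy lemma} ii).

Let $k$ be even. By Lemma \ref{homotopy lemma} iii), the family $(o(s))_s$ is bounded. It is $G$-invariant and vanishes on $M'$. By the homotopy addition theorem it is a cocycle: for every $(k+2)$-simplex $t$,
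$$
\sum_j(-1)^j\,o(d_jt)|_{D_t}=0,
$$
where the bar denotes the homomorphism induced by restriction. For a $k$-simplex $s$ define $c(s):=o(h(s))\in\pi_k(\HH_s)$. This makes sense because $\pi_k(\HH_s)$ is a $\Q$-vector space. By Step 3, the cochain $c$ is bounded and $G$-invariant, and vanishes on $M'$. Applying $o$ to \eqref{prism} gives
$$
\sum_j(-1)^j\,c(d_js)|_{D_s}=o(s)\qquad\textrm{for every $(k+1)$-simplex }s.
$$
Regard the maps $\Phi_s$, for $k$-simplices $s\notin M'$, as a single map from $\Delta^k$ to a product. By Lemma \ref{homotopy lemma} iii), $c$ is an element of $\pi_k$ of this product. Change the map, relative to $\partial\Delta^k$, by $-c$. The new family is again equicontinuous, and all its obstruction classes vanish. By the injectivity in Lemma \ref{homotopy lemma} iii), it extends equicontinuously over the $(k+1)$-simplices outside $M'$. The simplices of a given dimension are modified at most once, so the induction produces a family on $M$.

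\emph{Step 5.} Each $p\in N$ is an interior point of a unique simplex of the barycentric subdivision, and the last term of that simplex is $\supp p$. Let $\Phi_p$ be the value of the family at this point. It is injective because $\iota$ is, and i) follows from b).

If $\supp p'\subseteq\supp p$, then the segment from $p$ to $p'$ is covered by at most $k!$ barycentric simplices with last term $\supp p$. In this case ii) follows from a) and c). In general, compare $p$ and $p'$ with the normalization of $\min(p,p')$. This measure is close to both, and its support is contained in both supports.
\end{proof}

\section{AF-embeddings of crossed products}\label{sec:embeddings}

We retain the notation of the previous section.

\subsection{From approximate to exact covariance}
\begin{lem}\label{intertwining}
Let $S_1\subseteq S_2\subseteq\dots$ be finite sets containing $e$ whose union is $G$. There is an increasing sequence $(A_k)$, chosen among the algebras $D_j$, with the following property. Suppose that $\beta$ is an action of $G$ on a $C^*$-algebra $B$ and that $\psi_k:A_k\to B$ are injective homomorphisms satisfying
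\begin{itemize}
\item[i)] $\|\psi_k-\psi_{k+1}|_{A_k}\|\leq1/4$,
\item[ii)] $\|\beta_g(\psi_k(a))-\psi_k(\al_g(a))\|\leq2^{-k}\|a\|$ whenever $g\in S_k$ and $a,\al_g(a)\in A_k$.
\end{itemize}
Then $D\rtimes G$ embeds into $B\rtimes G$.
\end{lem}
\begin{proof}
Choose non-empty finite sets $F_k\subseteq G$ with $|gF_k\triangle F_k|\leq2^{-k}|F_k|$ for $g\in S_k$. Among the algebras $D_j$, choose $A_k'$ containing $\al_h^{-1}(D_k)$ for all $h\in F_k$. Then choose $A_k\supseteq A_{k-1}$ containing $\al_h(A_k')$ for all $h\in S_kF_k$.

Given the maps $\psi_k$, put $e_k:=\psi_k(1)$ and
$$
z_k:=\frac1{|F_k|}\sum_{h\in F_k}z\big(\psi_k\circ\al_h|_{A_k'},\ \psi_{k+1}\circ\al_h|_{A_k'}\big)\in e_kBe_{k+1}.
$$
The contraction $z_k$ is within $1/4$ of $e_k$ and of $e_{k+1}$. As $D_k\subseteq\al_h(A_k')$ for $h\in F_k$, we have $\psi_k(a)z_k=z_k\psi_{k+1}(a)$ for $a\in D_k$. By ii) and the choice of $F_k$,
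$$
\|\beta_g(z_k)-z_k\|\leq3\cdot2^{-k},\qquad g\in S_k .
$$
The polar part of $z_k$ is $w_k=z_k\chi(z_k^*z_k)$, where $\chi$ is a fixed smooth function with compact support in $(0,\infty)$ that equals $t^{-1/2}$ on $[9/16,1]$. Such a function is operator Lipschitz. Hence there is a constant $c$ with $\|\beta_g(w_k)-w_k\|\leq c2^{-k}$ for $g\in S_k$. Moreover, $w_k^*w_k=e_{k+1}$, $w_kw_k^*=e_k$, and $w_k\psi_{k+1}(a)w_k^*=\psi_k(a)$ for $a\in D_k$.

Put $v_k:=e_1w_1\cdots w_{k-1}$. The formula $\pi(a):=v_k\psi_k(a)v_k^*$, $a\in D_k$, defines a unital embedding $\pi:D\to e_1Be_1$. Let $u_g$ be the canonical unitaries in the multiplier algebra of $B\rtimes G$. For $g\in S_k$ we have
$$
\|v_{k+1}u_gv_{k+1}^*-v_ku_gv_k^*\|\leq\|w_ku_gw_k^*-e_ku_ge_k\|\leq(c+1)2^{-k}.
$$
So $U_g:=\lim_kv_ku_gv_k^*$ exists and belongs to $Bu_g$. By ii), the projections $e_k$ asymptotically commute with $u_g$. Therefore $U$ is a unitary representation of $G$ in $e_1(B\rtimes G)e_1$. Again by ii), $U_g\pi(a)U_g^*=\pi(\al_g(a))$. The homomorphism $\pi\rtimes U$ intertwines the canonical faithful conditional expectations and is injective on $D$. Hence it is injective.
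\end{proof}

\subsection{The embedding theorem}
Recall that a metric space has asymptotic dimension at most $d$ if, for every $R$, it is covered by $d+1$ families of uniformly bounded sets such that distinct members of the same family are more than $R$ apart. Virtually polycyclic groups have finite asymptotic dimension, see \cite{BD}.

\begin{lem}\label{maps}
Let $T\subseteq G$ be a finite symmetric set generating a subgroup of asymptotic dimension at most $d$. Let $\eta>0$ and $j,j'\in\N$. There is a map $\xi:G\to N$ with finite range such that, for all $x\in G$,
\begin{itemize}
\item[i)] $|\supp\xi(x)|\leq d+1$, and all second coordinates in $\supp\xi(x)$ exceed $j'$;
\item[ii)] $D_j\subseteq D_{\xi(x)}$;
\item[iii)] $\|\xi(gx)-g\xi(x)\|_1<\eta$ for $g\in T$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\varrho(x,x')$ be the word length of $x'x^{-1}$ with respect to $T$; it is infinite if $x'x^{-1}\notin\langle T\rangle$. Fix an integer $R>4(d+1)/\eta$. Working in each coset, cover $G$ by families $\mathcal U_0,\dots,\mathcal U_d$ of uniformly bounded non-empty sets such that distinct members of one family are more than $3R$ apart. Pick $x_U\in U$ for each member $U$, and put $\lambda_U(x):=\max\{0,1-\varrho(x,U)/R\}$. Given $n>j'$, let $\xi(x)$ be the normalization of
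$$
\sum_{i=0}^d\sum_{U\in\mathcal U_i}\lambda_U(x)\,\delta_{(xx_U^{-1},\,n+i)} .
$$
This measure has total mass at least $1$, and each family contributes at most one term. This gives i) and iii). The elements $xx_U^{-1}$ that occur lie in a finite set independent of $x$ and $n$. So $\xi$ has finite range, and ii) holds once $n$ is large.
\end{proof}

\begin{thm}\label{embedding}
Let $G$ be a countable amenable group whose finitely generated subgroups have finite asymptotic dimension. For a combinatorial action $\al$ of $G$ on an AF algebra $D$, the following conditions are equivalent:
\begin{itemize}
\item[i)] $D\rtimes G$ is AF-embeddable,
\item[ii)] $D\rtimes G$ is quasidiagonal,
\item[iii)] $D\rtimes G$ is stably finite,
\item[iv)] $\al$ is incompressible.
\end{itemize}
\end{thm}
\begin{proof}
The implications i)$\Rightarrow$ii)$\Rightarrow$iii) always hold. If the class of a non-zero projection $p$ is a coboundary, then $[p]=0$ in $K_0(D\rtimes G)$. Hence $p\oplus1_n\sim1_n$ for some $n$. This proves iii)$\Rightarrow$iv).

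Assume iv). The action on the unitization of $D$ is again combinatorial. It is incompressible, since its coboundaries lie in $K_0(D)$. So we may assume that $1\in D_1$, and use Theorem \ref{family}.

Choose increasing finite symmetric sets $T_n\ni e$ with union $G$, and let $d_n$ be the asymptotic dimension of $\langle T_n\rangle$. Let $\delta_n(\varepsilon)$ be the number given by Theorem \ref{family} ii) for supports of size at most $d_n+d_{n+1}+2$. Choose integers $L_n>2/\delta_n(1/4)$. Put $k_1:=1$ and $k_{n+1}:=k_n+L_n$, and let $S_k:=T_n$ for $k_n\leq k<k_{n+1}$. Lemma \ref{intertwining} now provides the algebras $A_k$.

By Lemma \ref{maps} there are maps $\xi_n:G\to N$ with finite ranges, using pairwise disjoint sets of second coordinates, such that $|\supp\xi_n(x)|\leq d_n+1$ and
\begin{equation}\label{estimates}
A_{k_{n+1}}\subseteq D_{\xi_n(x)},\qquad
\|\xi_n(gx)-g\xi_n(x)\|_1<\min_{i\leq n}\delta_i(2^{-k_{i+1}})\quad\textrm{for } g\in T_n .
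\end{equation}
The indicator functions of the level sets of the $\xi_n$ generate a separable unital $G$-invariant subalgebra of $\ell^\infty(G)$. The maps $\xi_n$ extend to locally constant maps on its spectrum, and \eqref{estimates} continues to hold there. Let $Y$ be a minimal closed invariant subset of this spectrum. Put $B:=C(Y,E\otimes\K)$, with the action $\beta$ by translation in $Y$.

For $k=k_n+i$ with $0\leq i<L_n$ define
$$
p_k(y):=\Big(1-\frac i{L_n}\Big)\xi_n(y)+\frac i{L_n}\,\xi_{n+1}(y)\in N,
\qquad \psi_k(a)(y):=\Phi_{p_k(y)}(a),\quad a\in A_k .
$$
These are injective homomorphisms $A_k\to B$. Since $\|p_k(y)-p_{k+1}(y)\|_1=2/L_n$, they satisfy condition i) of Lemma \ref{intertwining}. By equivariance of $\Phi$,
$$
\beta_g(\psi_k(a))(gy)=\Phi_{p_k(y)}(a)=\Phi_{gp_k(y)}(\al_g(a)).
$$
Comparing this with $\Phi_{p_k(gy)}(\al_g(a))$ by means of \eqref{estimates}, we get condition ii). Consequently $D\rtimes G$ embeds into
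$$
B\rtimes G\cong E\otimes\K\otimes(C(Y)\rtimes G),
$$
which is AF-embeddable by Theorem \ref{schafhauser}.
\end{proof}

\section{Compressible names and infinite projections}\label{sec:infinite}

\subsection{Positive indices}
In this section a \emph{trace} is a densely defined lower semicontinuous trace. A trace $\tau$ on a $C^*$-algebra $I$ is finite on the Pedersen ideal and induces a homomorphism $\tau_*:K_0(I)\to\R$. We denote its dimension function by $d_\tau$.

We need the following comparison principle. Suppose that $I$ is exact, that $x,y\in\Cu(I)$ with $y$ full, and that there is $\gamma<1$ with $d_\tau(x)\leq\gamma d_\tau(y)$ for all traces $\tau$. Then
\begin{equation}\label{comparison}
x'\ll x\quad\Longrightarrow\quad kx'\leq ky\ \textrm{ for some }k\geq1 .
\end{equation}
This follows from \cite[Proposition 2.2.6]{Robert}. Indeed, functionals on $\Cu(I)$ come from lower semicontinuous quasitraces \cite{ERS}, and these are additive by exactness \cite{Haagerup}, \cite{BlK}. Those which are finite on $y$ are densely defined, because $y$ is full.

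\begin{lem}\label{index lemma}
Let $A$ be a separable unital exact $C^*$-algebra. Let $I\neq\{0\}$ be an ideal containing a positive element $h$ such that $(h-1)_+$ is full in $I$. Suppose that $x\in K_0(I)$ has image $0$ in $K_0(A)$, and that $\tau_*(x)>0$ for every non-zero trace $\tau$ on $I$. Then $A$ is not stably finite.
\end{lem}
\begin{proof}
The class $x$ is the index of a unitary matrix over $A/I$. Lift this unitary to a contraction, and let $a\in M_n(A)$ be the direct sum of this lift and $(1-h)_+$. Then $a$ also lifts a unitary of index $x$. Put $b:=a^*a$ and $c:=aa^*$.

Let $f:[0,1]\to[0,1]$ be continuous, equal to $1$ near $0$ and to $0$ near $1$. Then $f(b)$ and $f(c)$ lie in the Pedersen ideal of $M_n(I)$, and they are full by the choice of $h$. The element $a'=a\,\varphi(b)$, where $\varphi(t)^2t=1-f(t)$ and $\varphi\geq0$, lifts the same unitary as $a$. It satisfies $1-a'^*a'=f(b)$ and $1-a'a'^*=f(c)$. So the standard formula for the index map gives
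\begin{equation}\label{index formula}
\tau_*(x)=\tau(f(b))-\tau(f(c)).
\end{equation}

Fix $0<t_0<t_1<\dots<1/2$. For $j\geq1$ let $f_j$ equal $1$ on $[0,t_{j-1}]$, equal $0$ on $[t_j,1]$, and be linear in between. Let $e:=f(b)$ for some $f$ as above which equals $1$ on $[0,1/2]$. Then $d_\tau(f_j(b))\leq\tau(e)$ for all $j$. Since $e$ is full, the traces with $\tau(e)=1$ form a compact (possibly empty) set for pointwise convergence on the Pedersen ideal. By \eqref{index formula}, $\tau_*(x)$ is continuous on this set. Hence there is $\delta>0$ with $\tau_*(x)\geq\delta\tau(e)$ for all $\tau$. Take $m\geq5/\delta$ and define elements of $\Cu(I)$ by
$$
y':=[f_1(b)]+\sum_{j=1}^m[f_{j+1}(c)],\qquad
y:=[f_2(b)]+\sum_{j=1}^m[f_{j+2}(c)],\qquad
w:=\sum_{j=1}^m[f_j(b)].
$$
Then $y'\ll y$. By \eqref{index formula},
$$
d_\tau(f_{j+2}(c))\leq\tau(f_{j+3}(c))\leq d_\tau(f_{j+3}(b))-\delta\tau(e).
$$
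Summing over $j$ and using $d_\tau(w)\leq m\tau(e)$, we get
$$
d_\tau(y)\leq d_\tau(w)+(4-m\delta)\tau(e)\leq(1-1/m)\,d_\tau(w).
$$
By \eqref{comparison}, $ky'\leq kw$ for some $k\geq1$.

In $\Cu(A)$ we have $[(c-t_j)_+]=[(b-t_j)_+]$ and
$$
[1_n]\leq[(c-t_j)_+]+[f_{j+1}(c)],\qquad[(b-t_j)_+]+[f_j(b)]\leq[1_n].
$$
Therefore
$$
km[1_n]+k[f_1(b)]\leq k\sum_{j=1}^m[(c-t_j)_+]+ky'\leq k\sum_{j=1}^m[(b-t_j)_+]+kw\leq km[1_n].
$$
Since $f_1(b)\neq0$, the unit of $M_{kmn}(A)$ is an infinite projection by \cite[Lemma 3.1]{KR}.
\end{proof}

\subsection{Cohomology of the space of names}
In this subsection $G$ is a lattice in a connected, simply connected solvable Lie group $L$ of dimension $d$. The main example is $\Z^d\subseteq\R^d$. Then $L$ is homeomorphic to $\R^d$, and $G$ is cocompact and torsion free.

For a second countable locally compact $G$-space $W$ put $\Omega_W:=(L\times W)/G$. We use sheaf cohomology with compact supports and rational coefficients, see \cite{Bredon}. Green's imprimitivity theorem \cite{Green}, Connes' Thom isomorphism \cite{Connes} and the Chern character give an isomorphism
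\begin{equation}\label{chern}
\ch:K_0(C_0(W)\rtimes G)\otimes\Q\longrightarrow\bigoplus_{j\equiv d\ (\mathrm{mod}\ 2)}H^j_c(\Omega_W).
\end{equation}
It is natural for proper equivariant maps and for inclusions of invariant open sets.

\begin{lem}\label{descent}
Let $\V$ be a finite closed cover of a compact metrizable $G$-space $X$, and let $q:Z=Z(\V)\to X$ be the projection. Then $q^*:H^j(\Omega_X)\to H^j(\Omega_Z)$ is surjective for $j<d$.
\end{lem}
\begin{proof}
Let $\F:=q_*\Q$, a $G$-equivariant sheaf on $X$. Every equivariant sheaf $\mathcal G$ on $X$ pulls back to $L\times X$ and descends to a sheaf $\overline{\mathcal G}$ on $\Omega_X$. The map $\Omega_Z\to\Omega_X$ is proper with zero-dimensional fibres, so $H^j(\Omega_Z)=H^j(\Omega_X,\overline\F)$. By the long exact sequence it suffices to show that $H^j(\Omega_X,\overline{\F/\Q})=0$ for $j<d$.

The stalk of $\F$ at $x$ consists of the locally constant functions on $\prod_g\mathsf A(g^{-1}x)$. For a finite set $T\subseteq G$, let $\F^T$ be the subsheaf of functions which, on each fibre, depend only on the coordinates in $T$. Put $\F_k:=\sum_{|T|\leq k}\F^T$. Then $\F_0=\Q$ and $\bigcup_k\F_k=\F$. For $k\geq1$ the natural map
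$$
\bigoplus_{|T|=k}\mathcal G_T\longrightarrow\F_k/\F_{k-1},\qquad\textrm{where }\mathcal G_T:=\F^T\Big/\sum_{T'\subsetneq T}\F^{T'},
$$
is an isomorphism. This is seen on stalks, by splitting each tensor factor $\Q^{\mathsf A(g^{-1}x)}$ into the constants and a complement.

As $G$ is torsion free, it acts freely on the non-empty finite subsets of $G$, and so it permutes these summands freely. Let $p:L\times X\to\Omega_X$ be the covering map. It follows that $\overline{\F_k/\F_{k-1}}$ is a direct sum of sheaves $p_!(\mathrm{pr}_X^*\mathcal G_T)$, one for each orbit of sets $T$. For $j<d$ we have
$$
H^j(\Omega_X,p_!(\mathrm{pr}_X^*\mathcal G_T))=H^j_c(\R^d\times X,\mathrm{pr}_X^*\mathcal G_T)=H^{j-d}(X,\mathcal G_T)=0 .
$$
Cohomology on the compact space $\Omega_X$ commutes with direct sums and direct limits of sheaves. The assertion follows by induction on $k$ and passage to the limit.
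\end{proof}

\subsection{The main theorem}
We call a group \emph{locally virtually polycyclic} if all its finitely generated subgroups are virtually polycyclic. All abelian groups and all nilpotent groups have this property.

\begin{prop}\label{converse}
Let a countable locally virtually polycyclic group $G$ act on a compact metrizable space $X$. If some $\Sigma(\V)$ is not incompressible, then $C(X)\rtimes G$ is not stably finite.
\end{prop}
\begin{proof}
Let $f=\sum_i(b_i-b_i\circ g_i)$ be a non-zero non-negative coboundary on $\Sigma:=\Sigma(\V)$.

\emph{Step 1. Reduction to a lattice.} Stable finiteness passes to the crossed products by subgroups. Consider the subgroup generated by the $g_i$ and by the finitely many coordinates on which the $b_i$ depend. Restriction of names to this subgroup maps $\Sigma$ onto the corresponding subshift of names, and $f$ and the $b_i$ factor through this map. So we may assume that $G$ is virtually polycyclic.

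By \cite[Theorem 4.28]{Rag}, $G$ has a finite index subgroup $G'$ which is a lattice in a connected, simply connected solvable Lie group. Write $G=\bigsqcup_{t\in T}G't$. As a $G'$-space, $\Sigma$ is the subshift of names for the join of the covers $t\V$, $t\in T$. The sum of the functions $f\circ s$, where $s$ runs through representatives of $G/G'$, is a non-zero non-negative coboundary for $G'$. Thus we may assume that $G=G'$.

\emph{Step 2. The ideal.} Let
$$
\Sigma_0:=\{z\in\Sigma: f(gz)=0\textrm{ for all }g\in G\},\qquad\Sigma_1:=\Sigma\setminus\Sigma_0 .
$$
Suppose that $z,z'\in\Sigma$ differ in finitely many coordinates. Then each sum $\sum_g(b_i(gz)-b_i(gz'))$ has finitely many non-zero terms and is unchanged when $g$ is replaced by $g_ig$. Hence $\sum_g(f(gz)-f(gz'))=0$. Since $f\geq0$, we see that $z\in\Sigma_0$ implies $z'\in\Sigma_0$. The names of a point $x$ form a product, in which the finite modifications of any one name are dense. As $\Sigma_0$ is closed, either all names of $x$ lie in $\Sigma_0$ or none does.

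Put $Z:=Z(\V)$, and let $q:Z\to X$ and $r:Z\to\Sigma$ be the projections. We have shown that there is a closed invariant set $X_0\subseteq X$, with non-empty complement $X_1$, such that
$$
Z_i:=q^{-1}(X_i)=r^{-1}(\Sigma_i),\qquad i=0,1.
$$
Let $A:=C(X)\rtimes G$ and $I:=C_0(X_1)\rtimes G$. The set $q(\{f\circ r>0\})$ is a compact subset of $X_1$ that meets every orbit in $X_1$. If $h\in C_c(X_1)_+$ equals $2$ on this set, then $(h-1)_+$ is full in $I$.

\emph{Step 3. The $K$-theory class.} The function $f$ has compact support in $\Sigma_1$ and defines a class $[f]\in K_0(C_0(\Sigma_1)\rtimes G)$. Its image in $K_0(C(\Sigma)\rtimes G)$ is zero, since $f$ is a coboundary. The space $\Omega_{\Sigma_1}$ is locally a product of $\R^d$ and a zero-dimensional space, so it has no cohomology above degree $d$. Therefore
$$
\omega:=r^*\ch[f]\in\bigoplus_{j\leq d}H^j_c(\Omega_{Z_1}),
$$
and $\omega$ has image zero in $H^*(\Omega_Z)$. By the long exact sequence, $\omega=\partial\eta$ for some $\eta\in\bigoplus_{j<d}H^j(\Omega_{Z_0})$, whose degrees have the parity of $d-1$.

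Now $Z_0$ is the space of names over $X_0$. By Lemma \ref{descent}, $\eta=q^*\eta'$ for some $\eta'\in H^*(\Omega_{X_0})$ of the same parity. The class $\partial\eta'\in H^*_c(\Omega_{X_1})$ has image zero in $H^*(\Omega_X)$ and pulls back to $\omega$. Using \eqref{chern} and clearing denominators and torsion, we obtain $x\in K_0(I)$ and an integer $m>0$ such that $x$ has image zero in $K_0(A)$ and
\begin{equation}\label{pullback}
q^*x=m\,r^*[f]\qquad\textrm{in }K_0(C_0(Z_1)\rtimes G).
\end{equation}

\emph{Step 4. Traces.} Let $\tau$ be a non-zero trace on $I$. On $C_c(X_1)$ it is given by a non-zero invariant Radon measure $\nu$. Let $\pi\rtimes U$ be the GNS representation of $\tau$, and extend $\tau$ to a normal trace on the von Neumann algebra $\mathcal M$ that it generates. The representation $\pi$ extends covariantly to the bounded Borel functions on $X_1$, with values in $\mathcal M$.

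Order the alphabet $\mathsf A$. Choosing the least available letter in every coordinate gives an equivariant Borel section $s:X\to Z$ of $q$. The covariant pair consisting of $\varphi\mapsto\pi(\varphi\circ s)$ and $U$ defines a homomorphism $C_0(Z_1)\rtimes G\to\mathcal M$. Composing it with $\tau$ we get a trace on $C_0(Z_1)\rtimes G$. This trace is densely defined because it is finite on $C_c(Z_1)$, and it extends $\tau$. By \eqref{pullback},
$$
\tau_*(x)=m\int_{X_1}f\circ r\circ s\,d\nu .
$$
The countably many translates of the Borel set $\{f\circ r\circ s>0\}$ cover $X_1$. So the integral is strictly positive, and Lemma \ref{index lemma} applies.
\end{proof}

\begin{thm}\label{main}
Let $G$ be a countable locally virtually polycyclic group, for instance $\Z^d$, acting on a compact metrizable space $X$. The following conditions are equivalent:
\begin{itemize}
\item[i)] $C(X)\rtimes G$ embeds into an AF algebra,
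\item[ii)] $C(X)\rtimes G$ is quasidiagonal,
\item[iii)] $C(X)\rtimes G$ is stably finite,
\item[iv)] $\Sigma(\V)$ is incompressible for every finite closed cover $\V$ of $X$,
\item[v)] $X$ is a factor of an incompressible zero-dimensional compact metrizable $G$-space.
\end{itemize}
\end{thm}
\begin{proof}
The implications i)$\Rightarrow$ii)$\Rightarrow$iii) always hold. Proposition \ref{converse} gives iii)$\Rightarrow$iv), and Lemma \ref{inverse limit} gives iv)$\Rightarrow$v). If $Z$ is an extension as in v), then $C(X)\rtimes G\subseteq C(Z)\rtimes G$, and the latter algebra is AF-embeddable by Theorem \ref{embedding}.
\end{proof}

\begin{cor}\label{noncompact}
Conditions i), ii), iii) are also equivalent for $C_0(X)\rtimes G$, where $G$ is as above and $X$ is a second countable locally compact Hausdorff space.
\end{cor}
\begin{proof}
Let $X^+$ be the one-point compactification. Then $C(X^+)\rtimes G$ is a split extension of $C^*(G)$ by $C_0(X)\rtimes G$. Suppose that the ideal is stably finite, and let $v$ be an isometry in a matrix algebra over $C(X^+)\rtimes G$. The image of $v$ over $C^*(G)$ is unitary, since $C^*(G)$ has a faithful trace. Multiplying $v$ by the adjoint of the lift of this unitary gives an isometry over the unitization of the ideal. So $v$ is unitary, and Theorem \ref{main} applies to $X^+$.
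\end{proof}

\begin{rem}
Bell \cite{Bell} proved that the crossed product by a free action of a countable abelian group on the circle is quasidiagonal, and left its AF-embeddability open. This now follows from Theorem \ref{main}.
\end{rem}

\section{Crossed products by endomorphisms}\label{sec:applications}

Passing to reversible systems, we can apply our results to irreversible dynamics.

\begin{cor}
Let $A$ be a separable commutative $C^*$-algebra. Each of the following algebras is AF-embeddable if and only if it is stably finite:
\begin{itemize}
\item[i)] the crossed product $A\rtimes_\al\N^d$ by $d$ commuting injective extendible endomorphisms;
\item[ii)] the crossed product of $A$ by a partial action, with clopen domains, of a countable locally virtually polycyclic group.
\end{itemize}
\end{cor}
\begin{proof}
In case i) the algebra is a full corner in the crossed product of the commutative algebra $\varinjlim(A,\al)$ by $\Z^d$, see \cite{Laca}. In case ii) the partial action has closed graph. By \cite{Abadie}, it is then the restriction of a global action on a locally compact Hausdorff space, and the two crossed products are Morita equivalent. In both cases Corollary \ref{noncompact} applies.
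\end{proof}

\begin{rem}
For commutative $A$, the natural reversible extension of \cite{kwa} is given by a partial homeomorphism with clopen domain and range, see \cite[Proposition 4.9 and Subsection 4.6]{kwa}. Thus the algebras $C^*(A,\al,J)$ are the rank one instances of ii).
\end{rem}

Higher-rank graph algebras are the basic examples with a noncommutative coefficient algebra. For cofinal graphs the next result is known from \cite{CHS}, \cite{Sch20}.

\begin{cor}\label{graphs}
Let $\Lambda$ be a countable row-finite $k$-graph without sources, with coordinate matrices $A_1,\dots,A_k$. The algebra $C^*(\Lambda)$ is AF-embeddable if and only if it is quasidiagonal, if and only if it is stably finite, if and only if the subgroup
$$
\sum_{i=1}^k(1-A_i^t)\,\Z\Lambda^0\subseteq\Z\Lambda^0
$$
contains no non-zero vector with non-negative entries.
\end{cor}
\begin{proof}
Let $D$ be the $C^*$-algebra of the skew product $\Lambda\times_d\Z^k$, with the action of $\Z^k$ by translation. By \cite[Section 5]{KP}, $D$ is AF and $D\rtimes\Z^k\cong C^*(\Lambda)\otimes\K$. For each $n\in\Z^k$, the elements $s_\mu s_\nu^*$, where $\mu$ and $\nu$ have a common source in $\Lambda^0\times\{n\}$, form a system of matrix units. By the Cuntz--Krieger relations, each of them is a finite sum of matrix units of any later level. Translations permute these elements, so the action is combinatorial.

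The group $K_0(D)$ is generated by the classes $[p_{(v,n)}]$, subject to the relations $[p_{(v,n)}]=\sum_wA_i(v,w)[p_{(w,n+e_i)}]$. These classes are non-zero and generate the positive cone. So the quotient of $K_0(D)$ by the coboundaries is the quotient of $\Z\Lambda^0$ by the displayed subgroup, and the last condition of the assertion is incompressibility. Now apply Theorem \ref{embedding}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abadie} F. Abadie, \emph{Enveloping actions and Takai duality for partial actions}, J. Funct. Anal. 197 (2003), 14--67.

\bibitem{BD} G. Bell, A. Dranishnikov, \emph{Asymptotic dimension}, Topology Appl. 155 (2008), 1265--1296.

\bibitem{Bell} J. Bell, \emph{Crossed product $C^*$-algebras associated with non-minimal actions on the circle}, arXiv:2604.18410.

\bibitem{BK} B. Blackadar, E. Kirchberg, \emph{Generalized inductive limits of finite-dimensional $C^*$-algebras}, Math. Ann. 307 (1997), 343--380.

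\bibitem{BlK} E. Blanchard, E. Kirchberg, \emph{Non-simple purely infinite $C^*$-algebras: the Hausdorff case}, J. Funct. Anal. 207 (2004), 461--513.

\bibitem{Bredon} G. E. Bredon, \emph{Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem{Brown} N. P. Brown, \emph{AF embeddability of crossed products of AF algebras by the integers}, J. Funct. Anal. 160 (1998), 150--175.

\bibitem{CHS} L. O. Clark, A. an Huef, A. Sims, \emph{AF-embeddability of 2-graph algebras and quasidiagonality of $k$-graph algebras}, J. Funct. Anal. 271 (2016), 958--991.

\bibitem{Connes} A. Connes, \emph{An analogue of the Thom isomorphism for crossed products of a $C^*$-algebra by an action of $\R$}, Adv. Math. 39 (1981), 31--55.

\bibitem{CL} G. Corach, A. R. Larotonda, \emph{Stable range in Banach algebras}, J. Pure Appl. Algebra 32 (1984), 289--300.

\bibitem{cuntz} J. Cuntz, \emph{Simple $C^*$-algebras generated by isometries}, Comm. Math. Phys. 57 (1977), 173--185.

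\bibitem{EHS} E. G. Effros, D. E. Handelman, C.-L. Shen, \emph{Dimension groups and their affine representations}, Amer. J. Math. 102 (1980), 385--407.

\bibitem{ERS} G. A. Elliott, L. Robert, L. Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. 133 (2011), 969--1005.

\bibitem{Green} P. Green, \emph{The local structure of twisted covariance algebras}, Acta Math. 140 (1978), 191--250.

\bibitem{GWY} E. Guentner, R. Willett, G. Yu, \emph{Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and $C^*$-algebras}, Math. Ann. 367 (2017), 785--829.

\bibitem{Haagerup} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014), 67--92.

\bibitem{IM} M. Izumi, H. Matui, \emph{Poly-$\Z$ group actions on Kirchberg algebras II}, Invent. Math. 224 (2021), 699--766.

\bibitem{KN} D. Kerr, P. W. Nowak, \emph{Residually finite actions and crossed products}, Ergodic Theory Dynam. Systems 32 (2012), 1585--1614.

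\bibitem{KR} E. Kirchberg, M. R{\o}rdam, \emph{Non-simple purely infinite $C^*$-algebras}, Amer. J. Math. 122 (2000), 637--666.

\bibitem{KP} A. Kumjian, D. Pask, \emph{Higher rank graph $C^*$-algebras}, New York J. Math. 6 (2000), 1--20.

\bibitem{kwa} B. K. Kwa\'sniewski, \emph{Ideal structure of crossed products by endomorphisms via reversible extensions of $C^*$-dynamical systems}, Internat. J. Math. 26 (2015), 1550022.

\bibitem{Laca} M. Laca, \emph{From endomorphisms to automorphisms and back: dilations and full corners}, J. London Math. Soc. 61 (2000), 893--904.

\bibitem{Lin} H. Lin, \emph{AF-embeddings of the crossed products of AH-algebras by finitely generated abelian groups}, Int. Math. Res. Pap. (2008), rpn007.

\bibitem{Paschke} W. L. Paschke, \emph{The crossed product of a $C^*$-algebra by an endomorphism}, Proc. Amer. Math. Soc. 80 (1980), 113--118.

\bibitem{Pimsner} M. V. Pimsner, \emph{Embedding some transformation group $C^*$-algebras into AF-algebras}, Ergodic Theory Dynam. Systems 3 (1983), 613--626.

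\bibitem{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Rainone} T. Rainone, \emph{MF actions and $K$-theoretic dynamics}, J. Funct. Anal. 267 (2014), 542--578.

\bibitem{Rieffel} M. A. Rieffel, \emph{The homotopy groups of the unitary groups of non-commutative tori}, J. Operator Theory 17 (1987), 237--254.

\bibitem{Robert} L. Robert, \emph{The cone of functionals on the Cuntz semigroup}, Math. Scand. 113 (2013), 161--186.

\bibitem{Sch15} C. Schafhauser, \emph{AF-embeddings of graph $C^*$-algebras}, J. Operator Theory 74 (2015), 177--182.

\bibitem{Sch20} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. 192 (2020), 309--352.

\bibitem{Spielberg} J. S. Spielberg, \emph{Embedding $C^*$-algebra extensions into AF algebras}, J. Funct. Anal. 81 (1988), 325--344.

\bibitem{SWZ} G. Szab\'o, J. Wu, J. Zacharias, \emph{Rokhlin dimension for actions of residually finite groups}, Ergodic Theory Dynam. Systems 39 (2019), 2248--2304.

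\bibitem{TWW} A. Tikuisis, S. White, W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017), 229--284.

\bibitem{Voi86} D. Voiculescu, \emph{Almost inductive limit automorphisms and embeddings into AF-algebras}, Ergodic Theory Dynam. Systems 6 (1986), 475--484.

\bibitem{Voi93} D. Voiculescu, \emph{Around quasidiagonal operators}, Integral Equations Operator Theory 17 (1993), 137--149.

\end{thebibliography}

\end{document}
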